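\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\b}{\beta}
\newcommand{\s}{\sigma}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[Endpoint estimates for spherical means]{Endpoint maximal estimates for \\ generalized spherical means \\ without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the radiality assumption from the power weighted $L^p$ estimates of Ciaurri, Nowak and Roncal for the generalized spherical maximal operator. In the plane we determine all orders, exponents and power weights for which it is bounded. This proves the planar case of a conjecture of Nowak, Roncal and Szarek, including its endpoint line. It also reveals a restriction on the weight that radial functions do not detect. For $n\ge3$ the conjecture is proved when $p>2(n+1)/(n-1)$, and for all $p$ assuming the recently announced local smoothing and square function estimates. The main step removes the $\e$-loss from local smoothing, by means of a power gain over Wolff's bound for circle tangencies.
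\end{abstract}

\maketitle

\section{Preliminaries and statement of results}

This paper takes up the study of weighted maximal estimates for generalized spherical means begun by Ciaurri, Nowak and Roncal \cite{CNR}. Their main theorem concerns radial functions. Our aim is to drop this restriction without losing the endpoints.

Let $n\ge2$ and $\b>(1-n)/2$. Denote by $M^\b_t$ the operator on $\RR^n$ with Fourier multiplier $m_\b(t|\xi|)$, where
$$
m_\b(s)=2^{\b+n/2-1}\Gamma(\b+n/2)\,s^{1-\b-n/2}J_{\b+n/2-1}(s),
$$
and put $M^\b_*f=\sup_{t>0}|M^\b_tf|$. Thus $M^0_t$ is the mean over spheres of radius $t$. Boundedness of $M_*^\b$ is understood as an a priori estimate on $C_c^\infty(\RR^n\setminus\{0\})$.

The radial problem is solved. Nowak, Roncal and Szarek sharpened \cite[Theorem 1.5]{CNR} so that it meets the necessary conditions of \cite[Proposition 1.6]{CNR}. In integer dimensions their result reads as follows.

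\begin{thm}[{\cite[Theorem A]{NRS}}]\label{thm:NRS}
Let $1<p<\infty$. Then $M^\b_*$ is bounded on the radial subspace of $L^p(\RR^n,|x|^\gamma dx)$ if and only if $\b>\frac1p+\frac{1-n}2$ and
\begin{equation}\label{c1}
-n<\gamma<np-n,\qquad 1-n-\b p\le\gamma<(n-1+\b)p-n.
\end{equation}
\end{thm}

For $\gamma=0$ these conditions become
\begin{equation}\label{c2}
\b>1-n+\frac np,\qquad \b>\frac1p+\frac{1-n}2,\qquad \b\ge\frac{1-n}p .
\end{equation}
This led to the following corrected and strengthened form of \cite[Conjecture 1.9]{CNR}.

\begin{conj}[{\cite[Conjecture 1.7]{NRS}}]\label{conj}
Let $1<p<\infty$. Then $M^\b_*$ is bounded on $L^p(\RR^n)$ if and only if \eqref{c2} holds.
\end{conj}

For $p\le2$ sufficiency is Stein's theorem \cite{St1}. For $p>2$, Miao, Yang and Zheng \cite{MYZ} and Liu, Shen, Song and Yan \cite[Proposition 4.1]{LSSY} showed that Sogge's local smoothing conjecture gives sufficiency when all inequalities in \eqref{c2} are strict. Their method does not reach the line $\b=(1-n)/p$, $p>q_n$, where
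$$
q_n=\frac{2n}{n-1}.
$$
See Roncal's survey \cite{Ro} for the present state of the problem. Power weights for general functions and $\b=0$ were treated by Duoandikoetxea and Vega \cite{DV}, and the critical power $\gamma=1-n$ by Lee \cite{Lee}; see also \cite{FLLRS}.

We write $(H_n)$ for the local smoothing estimate together with the cone square function estimate, both at the exponent $q_n$ and with an $\e$-loss. They are stated in \eqref{LS} and \eqref{SF} below. Guth, Wang and Zhang \cite{GWZ} proved $(H_2)$. For $n\ge3$ the first estimate has been announced by OpenAI \cite{OA}, and Temur \cite{Te} has derived the second from statements in \cite{OA}. We have not checked these manuscripts, so for $n\ge3$ we keep $(H_n)$ as a hypothesis.

Here is the main result.

\begin{thm}\label{thm:main}
Let $n\ge2$, $1<p<\infty$ and $\gamma\in\RR$. If $n\ge3$ and $p>2$, assume $(H_n)$. Then $M^\b_*$ is bounded on $L^p(\RR^n,|x|^\gamma dx)$ provided that \eqref{c1} and \eqref{c2} hold and
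\begin{equation}\label{c3}
\gamma<(n-1+2\b)p-2.
\end{equation}
\end{thm}

The converse needs no hypothesis.

\begin{propo}\label{prop:sharp}
Let $1<p<\infty$. If $M^\b_*$ is bounded on $L^p(\RR^n,|x|^\gamma dx)$, then \eqref{c1} and \eqref{c2} hold and $\gamma\le(n-1+2\b)p-2$. For $n=2,3$ the last inequality is strict.
\end{propo}

Condition \eqref{c3} follows from \eqref{c1} when $\b\ge(2-n)/p$, which under \eqref{c2} includes all $p\le2$. For $\b<(2-n)/p$ it is a new restriction, absent from the radial theory.

\begin{coro}
Let $1<p<\infty$. Then $M^\b_*$ is bounded on $L^p(\RR^2,|x|^\gamma dx)$ if and only if
$$
\b>\Big(\frac2p-1\Big)\vee\Big(\frac1p-\frac12\Big),\quad \b\ge-\frac1p,\quad -2<\gamma<2p-2,\quad -1-\b p\le\gamma<p-2+(\b\wedge2\b)p .
$$
\end{coro}

Given $(H_3)$, the answer is complete for $n=3$ as well. For $n\ge4$ and $\b<(2-n)/p$ we leave the case of equality in \eqref{c3} undecided. That case does not arise for $\gamma=0$, where our arguments give the following.

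\begin{coro}\label{cor:conj}
Conjecture \ref{conj} is true for $n=2$. For $n\ge3$ it is true when $p>2(n+1)/(n-1)$, and it is true for all $p$ if $(H_n)$ holds.
\end{coro}

These results rest on a local smoothing estimate without loss. Call $q$ \emph{admissible} if either $q=2(n+1)/(n-1)$, or $q=q_n$ and $(H_n)$ holds.

\begin{thm}\label{thm:end}
Let $n\ge2$, let $q$ be admissible and let $q<p<\infty$. If $\widehat f$ is supported in $\{1/2\le|\xi|\le2\}$, then
$$
\int_1^\infty\!\!\int_{\RR^n}\big|t^{-(n-1)/2}e^{it\sqrt{-\Delta}}f(y)\big|^p\,dy\,t^{n-1}dt\lesssim\|f\|_p^p .
$$
In particular, this holds in the plane for every $p>4$.
\end{thm}

Heo, Nazarov and Seeger \cite{HNS} proved such estimates for $n\ge4$ and $p>2(n-1)/(n-3)$. They also observed the following consequence, obtained by writing a radial convolution in polar coordinates and using H\"older's inequality in the radius. For $1<p<q'$, a radial function supported in $\{1/2\le|\xi|\le2\}$ is an $L^p$ Fourier multiplier if and only if its kernel is in $L^p$. So Theorem \ref{thm:end} gives this characterization in the plane for $1<p<4/3$. For earlier results with $n=3,4$ see Cladek \cite{Cl}.

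\subsection*{Structure of the paper}
Section \ref{sec:prep} collects kernel bounds and quoted estimates, and proves a new bound for tangencies of spheres. In Section \ref{sec:end} that bound yields almost orthogonality of the wave packets passing through a sparse set. The estimates with a loss are then needed only on small cubes, and Theorem \ref{thm:end} follows. Theorem \ref{thm:main} and Corollary \ref{cor:conj} are proved in Section \ref{sec:proof}, and Proposition \ref{prop:sharp} in Section \ref{sec:counter}.

\subsection*{Notation}
We put $\s=(n-1)/2$, $\nu=\b+\s$, $U_t=e^{it\sqrt{-\Delta}}$ and $\An_j=\{2^{-j}\le|\xi|\le2^j\}$. The spectrum of $f$ is the support of $\widehat f$. Points of $\RR^{n+1}$ are written $z=(y,t)$. For a unit vector $\w$, $L\ge1$ and $v\in\RR^n$ let
$$
z^\w=y+t\w,\qquad |v|_{L,\w}=|v\cdot\w|+L^{-1/2}|v| .
$$
Maximum and minimum are $\vee$ and $\wedge$. The exponent $\e>0$ is arbitrarily small and $D$ is arbitrarily large. Both may change from line to line, and the constants in $\lesssim$ and $\simeq$ may depend on them.

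\section{Technical preparation}\label{sec:prep}

\subsection{Kernel estimates}
Let $\Omega_L$ be a maximal $L^{-1/2}$-separated subset of $S^{n-1}$. For $\w\in\Omega_L$ let $P_{L,\w}$ be the usual smooth real Fourier cutoff to the sector $\{\xi\in\An_3:|\xi/|\xi|-\w|\le2L^{-1/2}\}$. We normalize so that the symbol of $\sum_\w P_{L,\w}^2$ is at most $1$, and equals $1$ on $\An_2$. Integration by parts gives (see \cite[Chapter IX, \S4]{St2})
\begin{equation}\label{k1}
|U_tP_{L,\w}g(y)|\lesssim L^{-\s}\int(1+|y+t\w-x|_{L,\w})^{-D}|g(x)|\,dx,\qquad|t|\le2L.
\end{equation}
For larger $|t|$ the constant grows polynomially in $|t|/L$. The bound persists if we insert a factor $P_{L',\w'}$ with $L'\le L$, or a fixed smooth cutoff. Splitting into sectors of aperture $t^{-1/2}$ and summing, one gets for $t\ge L$
\begin{equation}\label{k2}
|U_{\pm t}P_{L,\w}g(y)|\lesssim t^{-\s}\int\Big(1+\big||x-y|-t\big|+L^{1/2}\Big|\frac{x-y}t\mp\w\Big|\Big)^{-D}|g(x)|\,dx .
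\end{equation}

Call $g$ \emph{tame at scale $R$} if its spectrum lies in $\An_2$ and $\sup_\w\|P_{R,\w}g\|_\infty\lesssim1$. Writing $g=\sum P_{R,\w}^2g$ and using \eqref{k1}, we then have
\begin{equation}\label{tame}
\|U_tP_{L,\w}g\|_\infty\lesssim(R/L)^\s,\qquad L\le R,\quad|t|\le2R.
\end{equation}

Let $\sum_{l\in\mathbb Z}\Delta_l=I$ be a Littlewood--Paley decomposition, the symbol of $\Delta_l$ being supported in $2^l\An_1$. Let $\D_l$ be the family of dyadic cubes of side $2^{-l}$ in $\RR^n\times[2^{-l},\infty)$, and let $\D_l^0$ consist of those that meet $\{1/8\le t\le8\}$. For $2^lt\ge1$, and for $Q\in\D_l$ with lowest time $t_Q$, set
$$
A_lf(y,t)=(2^lt)^\b M_t^\b\Delta_lf(y),\qquad af(Q)=\sup_Q|A_lf|,\qquad\mathfrak m(Q)=2^{-l}t_Q^{2\s}.
$$
By the Bessel asymptotics, $m_\b(s)=s^{-\nu}\sum_\pm e^{\pm is}b_\pm(s)$ for $s\ge1/4$, where $b_\pm$ are symbols of order zero with non-zero limits at infinity. Hence
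\begin{align}
|A_lf(y,t)|&\lesssim2^lt^{-2\s}\int\big(1+2^l\big||x-y|-t\big|\big)^{-D}|f(x)|\,dx,\label{k3}\\
af(Q)&\lesssim t^{-\s}\sum_\pm\int(1+|x-y|)^{-D}|U_{\pm t}\Delta_0f(x)|\,dx,\qquad(y,t)\in Q\in\D_0.\label{k4}
\end{align}

\subsection{Estimates with a loss}
Local smoothing at the exponent $q$ is, after rescaling, the estimate
\begin{equation}\label{LS}
\int_{-T}^T\|U_tg\|_q^q\,dt\lesssim T^{\s(q-2)+\e}\|g\|_q^q,\qquad T\ge1,
\end{equation}
for $g$ with spectrum in $\An_3$. Next, for $\w\in\Omega_L$ let $V_\w$ be a function on $\RR^{n+1}$ whose spectrum lies within $1/L$ of the part of the light cone over the sector of $P_{L,\w}$. The square function estimate is
\begin{equation}\label{SF}
\Big\|\sum V_\w\Big\|_{q_n}\lesssim L^\e\Big\|\Big(\sum|V_\w|^2\Big)^{1/2}\Big\|_{q_n}.
\end{equation}
Hypothesis $(H_n)$ consists of \eqref{SF} and of \eqref{LS} for $q=q_n$. For $q=2(n+1)/(n-1)$, the decoupling theorem of Bourgain and Demeter \cite[Theorem 1.2]{BD} gives \eqref{LS} and, by H\"older's inequality,
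\begin{equation}\label{DEC}
\Big\|\sum V_\w\Big\|_q^q\lesssim L^{1+\e}\sum\|V_\w\|_q^q .
\end{equation}

For admissible $q$, rescaling \eqref{k4} and using Plancherel's theorem or \eqref{LS} gives
\begin{equation}\label{cells}
\sum_{Q\in\D^0_l}2^{-l}af(Q)^2\lesssim2^l\|f\|_2^2,\qquad\sum_{Q\in\D^0_l}2^{-l}af(Q)^q\lesssim2^{\e l}\|f\|_q^q .
\end{equation}
The following use of local smoothing goes back to Wolff \cite{Wo}.

\begin{lema}\label{lem:mult}
Let $q=2(n+1)/(n-1)$ and $0<\rho<1$. Let $\mu$ be a finite measure on $\RR^n\times[1,2]$ with $\mu(Q)\le\vartheta\ell$ for every dyadic cube $Q$ of side $\ell\ge\rho$. Then $F(x)=\rho^{-1}\mu\{z:||x-y|-t|\le C\rho\}$ satisfies
$$
\int F^{q'}\lesssim\rho^{-\e}\vartheta^{q'-1}\|\mu\|.
$$
\end{lema}

\begin{proof}
Take a Schwartz function $\phi\ge0$ with compact spectrum and $\phi\ge1$ on a large ball. For $g\ge0$ let $f=\rho^{-n}\phi(\cdot/\rho)*g$. Then $\int Fg\lesssim\int M_t^0f(y)\,d\mu$. By H\"older's inequality and \eqref{cells} with $\b=0$,
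$$
\int|A_lf|\,d\mu\lesssim\|\mu\|^{1/q'}\vartheta^{1/q}2^{\e l}\|g\|_q,\qquad1\le2^l\lesssim1/\rho.
$$
The lower frequencies together obey the same bound as $l=0$. Now sum in $l$ and use duality.
\end{proof}

\subsection{Tangencies of spheres}
We view $z=(y,t)$ as the sphere with center $y$ and radius $t$, so that $z^\theta$ is its point with normal $\theta$. For $0<\rho<1$ and each $\w\in\Omega_{1/\rho}$, tile $\RR^n$ by boxes of size $\rho\times\rho^{1/2}\times\dots\times\rho^{1/2}$ with short side parallel to $\w$. The boxes lying in a fixed large ball are the \emph{$\rho$-plates}. A plate $T$ has center $x_T$ and normal $\w_T$. The sphere $z$ \emph{touches} $T$ if $z^\theta\in AT$ for some $\theta$ with $|\theta-\w_T|\le A\rho^{1/2}$. Here $A$ is any fixed constant, which we enlarge when passing to coarser plates.

Let $\B\subset[0,1]^n\times[1,2]$ and $\W\subset\RR^n\times[4,\infty)$ be finite. Denote by $\TT_\rho(\B,\W)$ the set of $\rho$-plates touched by a member of each family. We use two elementary facts, valid for $\rho^{1/2}\le r\lesssim1$.
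\begin{itemize}
\item[(T1)] A sphere of radius at least $1$ touches $O(r^{2\s}\rho^{-\s})$ of the $\rho$-plates centered in a given ball of radius $r$.
\item[(T2)] Given $z\in\W$ and $z'\in\B$, the $\rho$-plates $T$ touched by $z$ with $|(z')^{\w_T}-x_T|\lesssim r$ lie in one ball of radius $O(r)$.
\end{itemize}
For (T2), note that $|y-y'+(t-t')\theta|\lesssim r$ determines $t\theta$ up to $O(r)$, since $t-t'\ge t/2$. Taking $r=\rho^{1/2}$ we get
\begin{equation}\label{triv}
\#\TT_\rho(\B,\W)\lesssim\#\B\,\#\W .
\end{equation}

In the plane we need Wolff's bound \cite[Lemma 1.4]{Wo}. Consider two $\rho$-separated families of $k_1$ and $k_2$ circles, with centers in a small disc and radii close to $1$. Suppose that, as subsets of $\RR^3$, they have diameters at most $d$ and mutual distances between $d$ and $100d$, where $d\simeq1$. Then at most $C_\e(k_1k_2)^\e((k_1k_2)^{3/4}+k_1+k_2)$ pairwise incomparable $\rho\times\rho^{1/2}$ rectangles are tangent to a circle of each family.

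\begin{lema}\label{lem:wolff}
If $n=2,3$, then $\#\TT_\rho(\B,\W)\lesssim\rho^{-\e}(\#\B\vee\#\W)(\#\B\wedge\#\W)^\s$.
\end{lema}

\begin{proof}
For $n=3$ this is \eqref{triv}. Let $n=2$. First consider any two families in a bounded part of $\RR^3$ at distance $\gtrsim1$ from each other, a negative radius meaning reversed orientation. Adding a constant $c$ to all radii and moving each plate $T$ by $c\w_T$ preserves touching. So we may add a large constant, rescale, split into $O(1)$ pieces and pass to maximal $\rho$-separated subsets. Each plate is comparable to $O(1)$ others, so Wolff's bound gives the claim.

It remains to treat the members of $\W$ of very large radius that meet the ball containing the plates. Each stays at distance at least $1$ from some vertex of a fixed large equilateral triangle surrounding that ball. Split $\W$ accordingly and invert about the vertex. The inversion maps plates into bounded dilates of plates, is $O(1)$-to-one on them, and preserves touching. It maps the two families of oriented circles into disjoint fixed compact subsets of $\RR^3$. So the first case applies.
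\end{proof}

For two families of $1/\delta$ spheres, Lemma \ref{lem:wolff} allows $\delta^{-1-\s}$ common $\delta$-plates, which is all the plates that they touch. We need a power gain exactly there. A gain for well-spaced circles is due to Maldague and Ortiz \cite{MO}; here no spacing is assumed.

\begin{propo}\label{prop:tang}
For each $n\ge2$ there is $\eta>0$ such that
$$
\#\TT_\delta(\B,\W)\lesssim\delta^{\eta-\s}(1+\delta\#\B)(\#\B+\#\W),\qquad0<\delta<1.
$$
\end{propo}

\begin{proof}
For $n\ge4$ use \eqref{triv}. Let $n=2,3$, and give each plate in $\TT=\TT_\delta(\B,\W)$ the mass $\delta^{1+\s}$. It suffices to find $\eta_0>0$ such that
\begin{equation}\label{goal}
\TT\text{ has mass }O(\delta^{\eta_0})\quad\text{whenever }\#\B,\#\W\le1/\delta.
\end{equation}
Indeed, if $\#\B+\#\W\le\delta^{\eta_0/2-1}$ we apply Lemma \ref{lem:wolff}. Otherwise we split both families into groups of at most $1/\delta$ spheres and apply \eqref{goal} to each pair of groups. Either way the claim holds with $\eta=\eta_0/5$.

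To prove \eqref{goal}, let $\mu$ be $\delta$ times counting measure on $\B$. Let $r_0$ be the least dyadic number with $r_0\ge\delta^{1/100}$, and let $r$ run through the dyadic numbers in $[\delta^{1/2},r_0]$. We will cover $\TT$ by $O(\log(2/\delta))$ sets, each of mass $O(\delta^{-\e}r_0^c)$ with a fixed $c>0$.

For $\rho\ge\delta^{1/2}$, assign to each $T\in\TT$ a \emph{parent} $\rho$-plate, which contains $x_T$ and has normal nearest to $\w_T$. A sphere touching $T$ touches its parents.

\smallskip\noindent\textbf{Step 1: heavy plates.}
With $C_0$ a large constant, call $T\in\TT$ \emph{$r$-heavy} if
\begin{equation}\label{heavy}
\mu\{z':|(z')^{\w_T}-x_T|\le C_0r\}\ge r^{5/4}.
\end{equation}
For an $r$-plate $S$, let $w/\delta$ and $b/\delta$ be the numbers of spheres in $\W$ and in $\B$ that touch $S$. By (T1), the children of $S$ have mass $O(r^\s(w\wedge b))$.

Now count triples $(T,z,z')$, where $T$ is an $r$-heavy child of $S$, $z\in\W$ touches $T$, and $z'$ belongs to the set in \eqref{heavy}. Both spheres touch $S$. By (T1) and (T2), each pair $(z,z')$ occurs $O(r^{2\s}\delta^{-\s})$ times. So the heavy children have mass $O(wb\,r^{2\s-5/4})$. The geometric mean of the two bounds, with exponents $1-\s$ and $\s$, is
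$$
O\big(r^{1/8}(w\wedge b)(w\vee b)^\s\big).
$$

On the other hand, there are $O(r^{-\e}(w\wedge b)^{-1}(w\vee b)^{-\s})$ plates $S$ with $w,b$ of given dyadic sizes (compare \cite{Wo,KOV}). To see this, draw $\lceil1/w\rceil$ spheres from $\W$ and $\lceil1/b\rceil$ from $\B$ at random. Each such $S$ is touched by both samples with probability $\gtrsim1$, and Lemma \ref{lem:wolff} applies to the samples. Summing over the dyadic sizes, the $r$-heavy plates have mass $O(\delta^{-\e}r^{1/8})$. We discard them, for all $r$.

\smallskip\noindent\textbf{Step 2: a stopping scale.}
Let $Q_r(z)$ be the dyadic cube of side $r$ containing $z$. The $z\in\B$ with $\mu(Q_{r_0}(z))<r_0^{n+2}$ have total measure $O(r_0)$. By (T1) they touch plates of mass $O(r_0)$, which we discard. For every other $z\in\B$ choose an $r$ maximizing $\mu(Q_r(z))/r$, and put $z$ in the class $\B_r$. Then $\mu(Q_r(z))\ge rr_0^{n+1}\ge r\delta^{1/25}$. If $r\le\delta^{1/4}$ this is at least $r^{5/4}$, so every plate of $\TT$ touched by $z$ is $r$-heavy.

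It remains to count the non-heavy plates touched by $\B_r$, for a fixed $r>\delta^{1/4}$.

\smallskip\noindent\textbf{Step 3: crowded pairs.}
Let $Q$ be a dyadic cube of side $r$ and let $\mu_Q$ be the restriction of $\mu$ to $\B_r\cap Q$. Since $r^2\ge\delta^{1/2}$, the choice of $r$ shows that Lemma \ref{lem:mult} applies to $\mu_Q$ with $\rho=r^2$ and $\vartheta=\mu(Q)/r$. For an $r^2$-plate $S$ let $b_Q(S)=\mu_Q\{z:z\text{ touches }S\}$. Call $(Q,S)$ \emph{crowded} if $b_Q(S)>r^{7/8}\mu(Q)$. In that case $F>r^{-1/8}\vartheta$ on $S$. Also $\sum_Sb_Q(S)\chi_S\lesssim r^2F$, by (T1). Therefore
$$
r^{2\s}\sum_{S:\,(Q,S)\text{ crowded}}b_Q(S)\lesssim\int_{\{F>r^{-1/8}\vartheta\}}F\lesssim\delta^{-\e}r^{(q'-1)/8}\mu(Q).
$$
By (T1), the left side controls the mass of those children of these $S$ that are touched by $\B_r\cap Q$. We sum over $Q$ and discard all such children.

\smallskip\noindent\textbf{Step 4: the remaining plates.}
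Let the $r^2$-plate $S$ be the parent of a remaining plate $T$. Let $\W(S)$ consist of the spheres in $\W$ touching $S$. Let $\B(S)$ consist of the $z\in\B_r$ touching $S$ for which $(Q_r(z),S)$ is not crowded. All these cubes $Q_r(z)$ lie in the set in \eqref{heavy}, and $T$ is not heavy. Hence $\mu(\B(S))\le r^{7/8}r^{5/4}=r^{17/8}$. By Lemma \ref{lem:wolff} and (T1), the number of remaining plates is at most
$$
\sum_S\#\TT_\delta(\B(S),\W(S))\lesssim\delta^{-\e}\Big(\frac{r^{17/8}}\delta\Big)^\s\sum_S\big(\#\B(S)+\#\W(S)\big)\lesssim\delta^{-\e-1-\s}r^{\s/8}.
$$
This proves \eqref{goal}.
\end{proof}

\begin{coro}\label{cor:tang}
Let $\ell\ge2$, $1\le h\le\ell^{1/4}$ and $\ell\le L\le h\ell$. Let $\B\subset[0,\ell]^n\times[\ell,2\ell]$ and $\W\subset\RR^n\times[4\ell,\infty)$ be finite. Let $X_\w$ be the set of $x$ for which the condition
$$
|x-z^\theta|_{\ell,\w}\le h\quad\text{for some }\theta\text{ with }|\theta-\w|\le h\ell^{-1/2}
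$$
is met by some $z\in\B$ and also by some $z\in\W$. Then
$$
\sum_{\w\in\Omega_L}|X_\w|\lesssim h^C\ell^{2\s-\eta}(1+\#\B/\ell)(\#\B+\#\W).
$$
\end{coro}

\begin{proof}
Dilate by $1/\ell$ and take $\delta=h^2/\ell$. Then $X_\w$ is covered by the plates of $\TT_\delta(\B,\W)$ whose normal is the element of $\Omega_{1/\delta}$ nearest to $\w$. Each has volume $\delta^{1+\s}$ and is used for $O(h^{3\s})$ values of $\w$.
\end{proof}

\section{The endpoint estimate for waves}\label{sec:end}

Fix an admissible $q$, and a constant $\kappa>0$ that is small in terms of $\eta$ and $n$. The \emph{weight} of a finite set $Z\subset\RR^n\times[1,\infty)$ is $N(Z)=\sum_{z\in Z}t^{2\s}$. For dyadic $R$ let $Z_R=\{z\in Z:R\le t<2R\}$.

\subsection{Wave packets through a finite set}
To the data $(Z,\tau,L,h)$, where $\tau\in\RR$ and $L,h\ge1$, we attach the sets
$$
W_\w=\{x:|x+\tau\w-z^\w|_{L,\w}\le h\text{ for some }z\in Z\},\qquad\w\in\Omega_L,
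$$
as well as an energy and a truncation,
$$
e(g)=\sum_\w\int_{W_\w}|U_\tau P_{L,\w}g|^2,\qquad\widetilde g=U_{-\tau}\sum_\w P_{L,\w}\big(\chi_{W_\w}U_\tau P_{L,\w}g\big).
$$
Then $e^{1/2}$ is a seminorm, and
\begin{equation}\label{contr}
\|\widetilde g\|_2^2\le e(g)\le\|g\|_2^2,\qquad\sum_\w|W_\w|\lesssim h^nL^{2\s}\#Z .
\end{equation}
It will matter that the first two inequalities have constant $1$.

\begin{lema}\label{lem:trunc}
Let $g$ be tame at scale $R$. Consider data $(Z,\tau,L,h)$ and $(Z',\tau',L',h')$ such that $Z'\subset Z$, $L'\le L\le R$, $\tau,\tau'\in[0,2R]$, $|\tau-\tau'|\le2L$, and $|t-\tau'|\le L'$ on $Z'$. Let $\widetilde g$ refer to the first data and $e'$ to the second. If $h\ge C_1h'$ with $C_1$ large, then
$$
e'(g-\widetilde g)\lesssim h^{-D}R^{2\s}\#Z'.
$$
This remains true if a fixed smooth Fourier cutoff is applied to $g-\widetilde g$. Moreover, $|U_t(g-\widetilde g)(y)|\lesssim h^{-D}R^\s$ for all $z\in Z$ with $|t-\tau|\le2L$.
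\end{lema}

\begin{proof}
The function $g-\widetilde g$ is given by the formula for $\widetilde g$, with each $W_\w$ replaced by its complement. After applying $P_{L',\w'}$, only the $O((L/L')^\s)$ terms with $|\w-\w'|\le4(L')^{-1/2}$ remain. Let $x\in W'_{\w'}$, so that $v=x+\tau'\w'-z^{\w'}$ has $|v|_{L',\w'}\le h'$ for some $z\in Z'$. Since $(\w-\w')\cdot\w=|\w-\w'|^2/2$,
$$
|x+\tau'\w-z^\w|_{L,\w}=|v+(\tau'-t)(\w-\w')|_{L,\w}\le Ch'\le h/2 .
$$
So $x+(\tau'-\tau)\w$ is at $|\cdot|_{L,\w}$-distance at least $h/2$ from the complement of $W_\w$. By \eqref{k1} and \eqref{tame}, $|U_{\tau'}P_{L',\w'}(g-\widetilde g)(x)|\lesssim h^{-D}(R/L')^\s$. Now integrate and use \eqref{contr}. The last assertion follows from \eqref{k1} in the same way.
\end{proof}

\subsection{Control on one cube}
The next bound combines an $L^2$ norm with a non-concentration property of wave packets, in the spirit of \cite{GWZ,GHLW}.

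\begin{lema}\label{lem:local}
Let $f$ have spectrum in $\An_1$, with $\|f\|_\infty\lesssim1$. Let $R\ge L^2$ and $\tau\in[R,2R]$. Let $Z\subset\mathbb Z^{n+1}$ lie in a cube of side $L$ that meets $\{t=\tau\}$, and let $e=e(f)$ correspond to $(Z,\tau,L,L^\kappa)$. Then
$$
\sum_{z\in Z}|U_tf(y)|^q\lesssim L^\e R^{\s(q-2)}e+L^{-1}R^{\s q}\#Z .
$$
\end{lema}

\begin{proof}
After a spatial translation, all $W_\w$ lie in $B(0,CL)$. Take a Schwartz function $\zeta$ with spectrum in $[-1,1]$ and $|\zeta|\ge1$ on $[-1,1]$. Put
$$
F_\w=\chi_{W_\w}U_\tau P_{L,\w}f,\qquad V_\w(\cdot,t)=\zeta((t-\tau)/L)\,U_{t-\tau}P_{L,\w}F_\w .
$$
The function $\sum V_\w$ has bounded spectrum in $\RR^{n+1}$, so its $L^q$ norm controls its $\ell^q$ norm on the lattice. In view of Lemma \ref{lem:trunc}, it is enough to show that
\begin{equation}\label{loc}
\Big\|\sum V_\w\Big\|_q^q\lesssim L^\e R^{\s(q-2)}e .
\end{equation}

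\smallskip\noindent\textbf{Case 1.} $q=2(n+1)/(n-1)$. Here $\s(q-2)=2$. We have $\|V_\w\|_\infty\lesssim(R/L)^\s$ and $\sum\|V_\w\|_2^2\lesssim Le$, so \eqref{DEC} gives \eqref{loc}.

\smallskip\noindent\textbf{Case 2.} $q=q_n$. For each $\w$ tile $\RR^n$ by boxes $T$ of size $1\times L^{1/2}\times\dots\times L^{1/2}$, with normal $\w$ and centers $x_T$. Let $c_T^2=L^{-\s}\int_T|F_\w|^2$, and keep only the boxes with $c_T\ne0$. Then $\sum c_T^2=L^{-\s}e$ and $c_T\lesssim(R/L)^\s$. We claim that for each $T$ and $1\le b\lesssim L$,
\begin{equation}\label{carl}
\sum_{T':\,|x_{T'}-x_T|_{L,\w}\le b}c_{T'}^2\lesssim L^\e b\,(R/L)^{2\s},
\end{equation}
where $T'$ has the same normal $\w$ as $T$. By the mean value theorem, for $t\ge L^2$ and $|y-x_T|\lesssim L$,
\begin{equation}\label{mvt}
\big||x-y|-|x-x_T|\big|\lesssim|y-x_T|_{L,\w}\Big(1+L^{1/2}\Big|\frac{x-x_T}t-\w\Big|\Big).
\end{equation}
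So by \eqref{k2}, on these $T'$ the function $U_\tau P_{L,\w}f$ changes by $O(R^\s L^{-D})$ when $f$ is restricted to
$$
\big\{x:\big||x-x_T|-\tau\big|\le CL^\e b,\ |x-x_T-\tau\w|\le CL^{\e-1/2}R\big\}.
$$
This set has measure $O(L^{n\e-\s}bR^{2\s})$, and Plancherel's theorem gives \eqref{carl}.

Define $V_T$ like $V_\w$, with $\chi_TF_\w$ in place of $F_\w$. By \eqref{k1},
$$
|V_T(y,t)|\lesssim c_T\big(1+|t-\tau|/L+|y+(t-\tau)\w-x_T|_{L,\w}\big)^{-D}.
$$
Hence $(\sum|V_\w|^2)^{1/2}\lesssim L^\e(\sum|V_T|^2)^{1/2}$, up to a term of $L^q$ norm $O(L^{-D}\max c_T)$, which is harmless in \eqref{loc}. Now apply \eqref{SF}, insert random signs in front of the $V_T$, and use \eqref{LS} with initial time $\tau-L^2$. Khintchine's inequality, used twice, bounds the main term by
\begin{equation}\label{far}
L^{2\s(q-2)+\e}\Big\|\sum_T|U_{-L^2}P_{L,\w}(\chi_TF_\w)|^2\Big\|_{q/2}^{q/2}\lesssim L^{2\s(q-2)-\s q+\e}\|G\|_{q/2}^{q/2}.
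\end{equation}
Here we used \eqref{k2} and \eqref{mvt}, and put
$$
G=\sum_Tc_T^2w_T^2,\qquad w_T(x)=\Big(1+\big||x-x_T|-L^2\big|+L^{1/2}\Big|\frac{x-x_T}{L^2}-\w\Big|\Big)^{-D}.
$$

We have $\int w_T\lesssim L^{3\s}$, so $\|G\|_1\lesssim L^{2\s}e$. To bound $\|G\|_2$ we use C\'ordoba's argument \cite{Co}. Let $T,T'$ have the same normal $\w$, and let $d=x_T-x_{T'}$. The region $|x|<L^2/2$ is negligible, and elsewhere $|x-x_T|=|x|-x_T\cdot x/|x|+O(1)$. In polar coordinates this gives
$$
\int w_Tw_{T'}\lesssim L^{-D}+L^{4\s}\int_{S^{n-1}}\big(1+|d\cdot\theta|+L^{1/2}|\theta-\w|\big)^{-D}d\theta\lesssim\frac{L^{3\s}}{1+|d|_{L,\w}}.
$$
Indeed, the set where the last parenthesis is at most $k$ has measure $O(k^nL^{-\s}/(1+L^{-1/2}|d|))$, and it is empty unless $|d\cdot\w|\le k(1+L^{-1/2}|d|)$.

Since $\sum_\w\max_Tw_T\lesssim1$, we have $G^2\lesssim\sum_\w(\sum_Tc_T^2w_T)^2$, where $T$ runs over the boxes with normal $\w$. Summing \eqref{carl} over dyadic $b$ therefore gives $\|G\|_2^2\lesssim L^\e(R/L)^{2\s}L^{2\s}e$. As $1<q/2\le2$, H\"older's inequality yields
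$$
\|G\|_{q/2}^{q/2}\lesssim L^\e(R/L)^{\s(q-2)}L^{2\s}e .
$$
Inserting this in \eqref{far} proves \eqref{loc}.
\end{proof}

\subsection{Almost orthogonality}

\begin{propo}\label{prop:orth}
Let $f$ have spectrum in $\An_1$, with $\|f\|_\infty\lesssim1$, and let $L_0$ be large. Let $Z=\bigcup_{R\ge L_0^2}Z_R$ be finite, of weight $N$. Assume that
\begin{equation}\label{sparse}
\#(Z_R\cap Q)\lesssim L^{1+\kappa}\quad\text{for all cubes $Q$ of side }L\in[L_0,R].
\end{equation}
After deleting points of total weight $O(L_0^{-\kappa}N)$, each $Z_R$ can be covered by disjoint cubes $Q$ of side $L_0$ so that
$$
\sum_R\sum_Qe_Q(f)\lesssim\|f\|_2^2+L_0^{-\kappa}N .
$$
Here $e_Q$ corresponds to $(Z_R\cap Q,\tau_Q,L_0,L_0^\kappa)$, where $\tau_Q\in[R,2R]$ lies in the time range of $Q$.
\end{propo}

\begin{proof}
\textbf{Step 1: grids.}
Fix an integer $K$ with $K^\kappa\ge C_1$. Given $R$, let $L_j=K^jL_0$ for $0\le j\le J$, where $L_J\le R<KL_J$. As in \cite{NTV}, take nested grids $\mathcal G_j$ of cubes of side $L_j$ and translate them at random. Delete each point of $Z_R$ that, for some $j$, lies within $L_j^{1-\kappa}$ of the boundary of its cube in $\mathcal G_j$. This has probability $O(L_0^{-\kappa})$, so some translation deletes no more than the permitted weight.

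For $Q\in\mathcal G_j$ meeting $Z_R$, choose $\tau_Q\in[R,2R]$ in the time range of $Q$, depending only on that range. Let $e_Q$ correspond to $(Z_R\cap Q,\tau_Q,L_j,L_j^\kappa)$.

\smallskip\noindent\textbf{Step 2: comparable radii.}
We show that every $g$ that is tame at scale $R$ satisfies
\begin{equation}\label{one}
\sum_{Q\in\mathcal G_0}e_Q(g)\lesssim\|g\|_2^2+L_0^{-\kappa}N(Z_R).
\end{equation}
Let $Q\in\mathcal G_{j+1}$ and $L=L_{j+1}$. For a child $Q'\in\mathcal G_j$ of $Q$, let $e^*_{Q'}$ and $\widetilde g$ correspond to $(Z_R\cap Q',\tau_Q,L,L^\kappa)$. By \eqref{contr}, $e_{Q'}(\widetilde g)\le\|\widetilde g\|_2^2\le e^*_{Q'}(g)$. So Lemma \ref{lem:trunc} gives
\begin{equation}\label{step}
e_{Q'}(g)^{1/2}\le e^*_{Q'}(g)^{1/2}+CL^{-1}N(Z_R\cap Q')^{1/2}.
\end{equation}
Let $Y_\w$ consist of the points that lie in the sets $W_\w$ of two different energies $e^*_{Q'}$. By \eqref{tame},
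\begin{equation}\label{over}
\sum_{Q'}e^*_{Q'}(g)\le e_Q(g)+C(R/L)^{2\s}\sum_\w|Y_\w| .
\end{equation}

A point of $Y_\w$ comes from $z,z'$ in different children with $|z^\w-(z')^\w|\le2L^{\kappa+1/2}$. Step 1 gives $|z-z'|\gtrsim L^{1-\kappa}$, and therefore $|t-t'|\gtrsim L^{1-\kappa}$. Cover $Q$ by $O(L^{2(n+1)\kappa})$ cubes of side $\ell=L^{1-2\kappa}$, and fix the one containing the earlier of the two points. Translate space-time so that it becomes $[0,\ell]^n\times[\ell,2\ell]$. This only translates each $Y_\w$, and the later point now has time at least $4\ell$. Corollary \ref{cor:tang} with $h=L^{2\kappa}$, together with \eqref{sparse}, gives
$$
\sum_\w|Y_\w|\lesssim L^{2\s-\eta+C\kappa}\#(Z_R\cap Q)\le L^{2\s-2\kappa}\#(Z_R\cap Q).
$$

Put $E_j=\sum_{Q\in\mathcal G_j}e_Q(g)$. By \eqref{step}, \eqref{over} and Minkowski's inequality,
$$
E_j^{1/2}\le E_{j+1}^{1/2}+CL_j^{-\kappa}N(Z_R)^{1/2}.
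$$
At level $J$ only $O(1)$ times $\tau_Q$ occur, and for each $\w$ the sets $W_\w$ of the different cubes have bounded overlap. So $E_J\lesssim\|g\|_2^2$, and summing in $j$ proves \eqref{one}.

\smallskip\noindent\textbf{Step 3: different radii.}
Let $W_{R,\w}$, $e_R$ and $\widetilde f_R$ correspond to $(Z_R,0,R,L_0^{2\kappa})$. The thickness $L_0^{2\kappa}$ is independent of $R$ and at most $R^\kappa$. Let $f_R$ be obtained from $\widetilde f_R$ by a fixed smooth Fourier cutoff, equal to $1$ on $\An_1$ and supported in $\An_2$. Then $f_R$ is tame at scale $R$ and $\|f_R\|_2^2\lesssim e_R(f)$. By Lemma \ref{lem:trunc}, $\sum_{Q\in\mathcal G_0}e_Q(f-f_R)\lesssim L_0^{-1}N(Z_R)$. Applying \eqref{one} to $f_R$, we are left to prove that
\begin{equation}\label{many}
\sum_Re_R(f)\lesssim\|f\|_2^2+L_0^{-\kappa}N .
\end{equation}

Call $x\in W_{R,\w}$ \emph{bad} if $|x-z^\theta|_{R,\w}\le R^{3\kappa}$ for some $z\in Z$ with $t\ge4R$ and some $\theta$ with $|\theta-\w|\le R^{3\kappa-1/2}$. Split $Z_R$ by a grid of spatial cubes of side $R$. For each cube apply Corollary \ref{cor:tang} with $\ell=L=R$, taking for $\W$ the spheres of $Z$ with $t\ge4R$ that pass within $CR$ of the cube. A sphere of radius $t$ is used $O((t/R)^{2\s})$ times. Hence the bad points have measure $O(R^{C\kappa-\eta}N)$, summed over $\w$. Since $|P_{R,\w}f|\lesssim1$, they contribute $O(L_0^{-\kappa}N)$ to \eqref{many}.

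Let $G_{R,\w}$ be the rest of $W_{R,\w}$, and put
$$
g_R=\sum_\w P_{R,\w}(\chi_{G_{R,\w}}P_{R,\w}f),\qquad\Sigma=\sum_R\sum_\w\int_{G_{R,\w}}|P_{R,\w}f|^2=\Big\langle\sum_Rg_R,f\Big\rangle .
$$
As in \eqref{contr}, $\sum\|g_R\|_2^2\le\Sigma$. Let $R'\ge4R$, $z\in Z_{R'}$ and $\w'\in\Omega_{R'}$, and suppose that $|x'-z^{\w'}|_{R',\w'}\le2R^\kappa$. Then $\theta=(x'-y)/|x'-y|$ satisfies $|\theta-\w'|\lesssim R^{\kappa-1/2}$ and $|x'-z^\theta|\lesssim R^{2\kappa}$. So if $|\w-\w'|\le4R^{-1/2}$, the point $x'$ is at $|\cdot|_{R,\w}$-distance at least $R^{3\kappa}/2$ from $G_{R,\w}$. Using \eqref{k1} first for $P_{R,\w}$ and then for $P_{R',\w'}$, we find that $P_{R',\w'}g_R=O(R^{-D})$ on $W_{R',\w'}$. Thus $|\langle g_R,g_{R'}\rangle|\lesssim R^{-1}N(Z_{R'})$. Consequently
$$
\Sigma^2\le\|f\|_2^2\,\Big\|\sum_Rg_R\Big\|_2^2\lesssim\|f\|_2^2\,(\Sigma+L_0^{-1}N),
$$
which gives \eqref{many}.
\end{proof}

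\subsection{Proof of Theorem \ref{thm:end}}
Put $\mathcal Tg(z)=t^{-\s}U_t\Delta_0g(y)$ for lattice points $z$ with $t\ge1$. It suffices to bound $\mathcal T$ from $L^p$ to $\ell^p$ with the weight $t^{2\s}$. The theorem then follows by rescaling and by averaging over translates of the lattice. By \eqref{k2}, $|\mathcal Tg|\lesssim\|g\|_\infty$.

Let $p>q$, let $E\subset\RR^n$ have finite positive measure, and let $Z$ be a finite set of lattice points of weight $N$. We will find $X\subset\RR^n$ with $|X|\le|E|/2$ such that
\begin{equation}\label{rwt}
\sum_{z\in Z}t^{2\s}|\mathcal Tg(z)|\lesssim N^{1/p'}|E|^{1/p}\qquad\text{whenever }|g|\le\chi_{E\setminus X}.
\end{equation}
Repeating this with $E\cap X$ in place of $E$, and so on, gives \eqref{rwt} for all $|g|\le\chi_E$. This is restricted weak type $(p,p)$ for every $p>q$, so interpolation will finish the proof.

Let $\Lambda=N/|E|$, so that the right side of \eqref{rwt} is $N\Lambda^{-1/p}$. By the $L^\infty$ bound we may assume that $\Lambda$ is large. Choose a dyadic $L_0$ with $L_0^\kappa\simeq\Lambda^2$.

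We first remove the dense part of $Z$, following \cite{HNS}. For $R\ge L_0^2$, call $z\in Z_R$ \emph{dense} if some ball $B(z,L)$ with $L_0\le L\le R$ contains more than $L^{1+\kappa}$ points of $Z_R$. By Vitali's lemma, the dense points of $Z_R$ are covered by balls $B(z_i,3\ell_i)$ with $L_0\le\ell_i\le R$ and $\sum\ell_i\le L_0^{-\kappa}\#Z_R$. Let $X$ be the union, over all $R$ and $i$, of the shells $\{x:||x-y_i|-t_i|\le7\ell_i\}$. Then $|X|\le CL_0^{-\kappa}N\le|E|/2$. If $|g|\le\chi_{E\setminus X}$, then \eqref{k2} gives $|\mathcal Tg|\lesssim L_0^{-1}$ at the dense points, which is enough.

The other points with $t\ge L_0^2$ satisfy \eqref{sparse}. Apply Proposition \ref{prop:orth} to them, with $f=\Delta_0g$. The deleted points contribute $O(L_0^{-\kappa}N)$ to \eqref{rwt}. For the rest, Lemma \ref{lem:local} gives
$$
\sum t^{2\s}|\mathcal Tg(z)|^q\lesssim L_0^\e\big(\|f\|_2^2+L_0^{-\kappa}N\big)\lesssim L_0^\e|E| .
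$$
The points with $t<L_0^2$ obey the same bound, by \eqref{LS}. By H\"older's inequality these two groups contribute $O(L_0^\e N\Lambda^{-1/q})$. Since $L_0$ is comparable to a fixed power of $\Lambda$ and $p>q$, a small $\e$ gives \eqref{rwt}. \qed

\section{Proof of the main theorem}\label{sec:proof}

Define
$$
Sf(y,t)=\sum_{l:\,2^lt\ge1}(2^lt)^{-\b}|A_lf(y,t)|,\qquad S_*f=\sup_{t>0}Sf(\cdot,t),\qquad S_kf=\sup_{2^{k-3}\le t\le2^{k+3}}Sf(\cdot,t).
$$
The frequencies $2^l<1/t$ are controlled by the Hardy--Littlewood maximal operator $\mathcal M$, so $M^\b_*f\lesssim\mathcal Mf+S_*f$. We also write $h_l=\sup|A_lf(\cdot,t)|$, the supremum being over $t\in[1/8,8]$ with $2^lt\ge1$.

\subsection{Control of $S_*$}
Let $q$ be admissible and $\D=\bigcup_l\D_l$. Theorem \ref{thm:end}, \eqref{k4} and rescaling give
\begin{equation}\label{lp}
\sum_{Q\in\D}\mathfrak m(Q)\,af(Q)^p\lesssim\sum_l\|\Delta_lf\|_p^p\lesssim\|f\|_p^p,\qquad q<p<\infty.
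\end{equation}
On the endpoint line there is no decay in $l$. To sum the pieces we use \eqref{lp} at a smaller exponent, an idea related to \cite{HNS,PRS}.

\begin{lema}\label{lem:sum}
Let $q<p<\infty$, $\mathcal F\subset\D$ and $I=\sum_{Q\in\mathcal F}\mathfrak m(Q)af(Q)^p$. Put $u_l=\sum_{Q\in\mathcal F\cap\D_l}(2^lt_Q)^{2\s/p}af(Q)\chi_Q$. Then
$$
\Big\|\sup_t\sum_lu_l(\cdot,t)\Big\|_p^p\lesssim I^{1-\e}\|f\|_p^{p\e}.
$$
\end{lema}

\begin{proof}
Linearize the supremum by a measurable function $t(y)$. Let $\mu$ be the image of Lebesgue measure under $y\mapsto(y,t(y))$, so that $\mu(Q)\le2^{-ln}$ for $Q\in\D_l$. From $(\sum u_l)^p\le p\sum_lu_l(\sum_{k\le l}u_k)^{p-1}$ we get
$$
\int\Big(\sum_lu_l\Big)^pd\mu\lesssim\sum_{s\ge0}(1+s)^{2p}I_s,\qquad I_s=\sum_l\int u_{l+s}u_l^{p-1}\,d\mu .
$$
H\"older's inequality gives $I_s\le I$. So it suffices to show that $I_s\lesssim2^{-cs}\|f\|_p^p$ for some $c>0$.

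Fix $p_1\in(q,p)$. For $Q\in\D_l$ let
$$
b_sf(Q)=\Big(2^{-sn}\sum_{Q'\in\D_{l+s},\,Q'\subset Q}af(Q')^{p_1}\Big)^{1/p_1}.
$$
By \eqref{lp}, the sublinear operator $b_s$ maps $L^{p_1}$ to $\ell^{p_1}(\D,\mathfrak m)$ with norm $O(2^{-2\s s/p_1})$.

The same bound holds from $L^\infty$ to $\ell^\infty$. Indeed, let $|f|\le1$, and let $y_Q$ be the spatial center of $Q$. The shell $\{x:||x-y_Q|-t_Q|\le C2^{-l}\}$ has measure $O(\mathfrak m(Q))=O(2^s\mathfrak m(Q'))$. By \eqref{lp}, the part of $f$ on this shell contributes $O(2^s)$ to $\sum af(Q')^{p_1}$. By \eqref{k3}, the remaining part contributes $O(2^{-sD})$.

By interpolation, the bound also holds from $L^p$ to $\ell^p(\D,\mathfrak m)$. H\"older's inequality on each $Q$, and then in the sum, now gives
\[
I_s\lesssim2^{2\s s/p}\sum_{Q\in\D}\mathfrak m(Q)\,b_sf(Q)\,af(Q)^{p-1}\lesssim2^{-2\s s(1/p_1-1/p)}\|f\|_p^p .\qedhere
\]
\end{proof}

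Taking $\mathcal F=\D$ we obtain
\begin{equation}\label{Sstar}
\|S_*f\|_p\lesssim\|f\|_p,\qquad q<p<\infty,\quad\b\ge(1-n)/p .
\end{equation}
For $p\le q_n$ all inequalities in \eqref{c2} are strict. There, boundedness of $M_*^\b$ on $L^p$ follows from \cite[Theorem 2]{St1} if $p\le2$, and from \eqref{LS} at $q_n$ and \cite[Proposition 4.1]{LSSY} if $p>2$. This proves the sufficiency part of Corollary \ref{cor:conj}. Necessity is contained in Proposition \ref{prop:sharp}.

\subsection{Control of $S_0$}
In this subsection we work under the assumptions of Theorem \ref{thm:main}. In particular, $q_n$ is admissible if $p>2$.

\begin{lema}\label{lem:out}
Let $\gamma_+=(np-n)\wedge((n-1+\b)p-n)\wedge(2\nu p-2)$. If $f$ is supported in $B(0,r)$, $r\le1$, then $\|S_0f\|_p\lesssim r^{\gamma_+/p-\e}\|f\|_p$.
\end{lema}

\begin{proof}
Write $\lambda=2^l\gtrsim1$. By \eqref{k3} and \eqref{cells},
$$
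\|h_l\|_1+\|h_l\|_\infty\lesssim\lambda\|f\|_1,\qquad\|h_l\|_2\lesssim\lambda^{1-n/2}\|f\|_2,\qquad\|h_l\|_\infty\lesssim r^{2\s}\|f\|_\infty .
$$
If $q_n$ is admissible, also $\|h_l\|_{q_n}\lesssim\lambda^{\e-2\s/q_n}\|f\|_{q_n}$. H\"older's inequality and interpolation give
$$
\frac{\|h_l\|_p}{\|f\|_p}\lesssim
\begin{cases}
\lambda r^{n/p'},&\lambda\le r^{-1},\\
\lambda^{1-n/p'},&\lambda\ge r^{-1},\ p\le2,\\
\lambda^{(2-n)/p}r^{2\s(1-2/p)},&r^{-1}\le\lambda\le r^{-2},\ p>2,\\
\lambda^{1/p-\s+\e},&\lambda\ge r^{-2},\ 2<p\le q_n .
\end{cases}
$$
Multiply by $\lambda^{-\b}$ and sum. The infinite series converge by \eqref{c2}. Up to a factor $r^{-\e}$, the sums are bounded by their terms at $\lambda=1,r^{-1},r^{-2}$. These terms are $r^{n/p'}$, $r^{n/p'-1+\b}$ and $r^{2\nu-2/p}$, as required.

There remains the range $\lambda\ge r^{-2}$ for $p>q_n$. Let $\mathcal F=\bigcup\D_l^0$. On these cubes $af(Q)\lesssim r^{2\s}\|f\|_\infty$. Interpolating with \eqref{lp} at an exponent close to $q_n$ gives $I^{1/p}\lesssim r^{2\s-2n/p-\e}\|f\|_p$. Since $\lambda^{-\b}\le r^{2\b+4\s/p}\lambda^{2\s/p}$, Lemma \ref{lem:sum} bounds this part of $S_0f$ in $L^p$ by $Cr^{2\nu-2/p-\e}\|f\|_p$.
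\end{proof}

\begin{lema}\label{lem:in}
We have $\int_{|x|\le1}(S_0f)^p|x|^\gamma\,dx\lesssim\|f\|_p^p$.
\end{lema}

\begin{proof}
Put $\gamma_0=1-n-\b p$, so that $\gamma\ge\gamma_0$. If $\b=(1-n)/p$, then $\gamma\ge0$ and \eqref{Sstar} applies. Otherwise \eqref{c2} gives $\gamma_0+p\varrho<0$, where
$$
\varrho=n/p-2\s/p'\quad\text{for }p\le2,\qquad\varrho=(n/p-\s)\vee0\quad\text{for }p\ge2.
$$
Let $B_k=[-2^k,2^k)^n$. We claim that for $s\ge0$,
\begin{equation}\label{inner}
\sum_l2^{-l}\sum_{\Box\subset B_{s-l}}\sup_\Box h_l^p\lesssim2^{s(p\varrho+\e)}\|f\|_p^p,
\end{equation}
where $\Box$ runs over the dyadic cubes in $\RR^n$ of side $2^{-l}$.

For $p>q_n$ this follows from \eqref{lp}. For $p=2$ it follows by rescaling from \eqref{k4} and the standard local energy estimate $\int_\RR\int_B|U_tg|^2\lesssim\rho\|g\|_2^2$ for balls $B$ of radius $\rho$. For $p=1$ we have $h_l\lesssim2^l\|f\|_1$. Hence the map $f\mapsto(\sup_\Box h_l)_{l,\Box}$ is of weak type $(1,1)$ with constant $O(2^{sn})$, when $(l,\Box)$ is given the mass $2^{-l}$. The Marcinkiewicz theorem gives \eqref{inner} for the other $p>1$.

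Now write $S_0f\lesssim\sum_{s\in\mathbb Z}H_s$, where $H_s=\sum_l2^{-l\b}h_l\chi_{B_{s-l}\setminus B_{s-l-1}}$. The terms of $H_s$ have disjoint supports. For $s\ge1$ use \eqref{inner} and $|x|^\gamma\le|x|^{\gamma_0}$. For $s\le0$ use the case $s=0$ of \eqref{inner} and $2^{-l(\b p+n+\gamma)}\lesssim2^{-l}$. This gives
$$
\int_{|x|\le1}H_s^p|x|^\gamma\,dx\lesssim\|f\|_p^p
\begin{cases}2^{s(\gamma_0+p\varrho+\e)},&s\ge1,\\2^{s(n+\gamma)},&s\le0.\end{cases}
$$
Both bounds decay geometrically in $|s|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By a smooth partition of unity write $f=\sum f_m$, with $f_m$ supported in $\{2^{m-1}\le|y|\le2^{m+1}\}$. Let $2^k\le|x|<2^{k+1}$ and $|m-k|>4$. On the support of $f_m$ we have $||x-y|-t|\ge(t\vee|x-y|)/2$, unless $t$ is within a factor $8$ of $2^{k\vee m}$. Where that inequality holds, \eqref{k3} bounds the kernel of $M_t^\b$ by $Ct^{-n}(1+|x-y|/t)^{-D}$. Therefore
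$$
M_*^\b f(x)\lesssim\mathcal Mf(x)+\sum_{|m-k|\le4}M_*^\b f_m(x)+\sum_{m<k-4}S_kf_m(x)+\sup_{m>k+4}S_mf_m(x).
$$

The first term is controlled because $|x|^\gamma$ is an $A_p$ weight. The second is controlled by the unweighted estimate obtained above. For the third, Lemma \ref{lem:out}, rescaling and $\gamma<\gamma_+$ give
$$
2^{k\gamma/p}\|S_kf_m\|_p\lesssim2^{-c(k-m)}2^{m\gamma/p}\|f_m\|_p
$$
with $c>0$, and Young's inequality for sequences applies. For the fourth, Lemma \ref{lem:in} and rescaling give
$$
\sum_m\int_{|x|\le2^m}(S_mf_m)^p|x|^\gamma\,dx\lesssim\sum_m2^{m\gamma}\|f_m\|_p^p\lesssim\int|f|^p|x|^\gamma\,dx .
$$
The theorem follows. \qed

\section{Counterexamples}\label{sec:counter}

\subsection{A single wave packet}
We place a wave packet, like the one in \cite[Lemma 3.5]{LSSY}, at the origin, where the weight is small. Let $c>0$ be small. Take $\Phi$ with $\Phi(0)=1$ such that $\widehat\Phi\ge0$ is smooth and supported in $\{c\le\xi_1\le2c,\ |\xi'|\le c\}$. For large $j$, a unit vector $\w$ and $|s|\le2^{-j}$, put
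$$
\phi_{j,\w,s}(y)=\Phi\big(4^j(y\cdot\w+s),2^jy^\perp\big),
$$
where $y^\perp$ is the component of $y$ orthogonal to $\w$. For $\gamma\ge0$,
\begin{equation}\label{pk1}
|\phi_{j,\w,s}(y)|\lesssim\big(1+4^j|y\cdot\w+s|+2^j|y|\big)^{-D},\qquad\int|\phi_{j,\w,s}|\,|y|^\gamma dy\lesssim2^{-j(n+1+\gamma)}.
\end{equation}

Suppose that $1\le|x|\le2$, $|x/|x|-\w|\lesssim2^{-j}$ and $|t-|x|-s|\le4^{-j}$. Then
\begin{equation}\label{pk2}
|M_t^\b\phi_{j,\w,s}(x)|\gtrsim4^{-j\nu}.
\end{equation}
To see this, insert the asymptotics of $m_\b$. The phase $(x+s\w)\cdot\xi-t|\xi|$ of one half-wave is $O(c)$ on the spectrum of the packet, so that term has size $\simeq4^{-j\nu}$. The other half-wave is concentrated near $-t\w$, and by a rescaled form of \eqref{k1} it is $O(2^{-jD})$ at $x$.

\subsection{Proof of Proposition \ref{prop:sharp}}
Translating $f$ to infinity shows that the weighted estimate implies the unweighted one. So \eqref{c1} and \eqref{c2} follow from the necessity part of Theorem \ref{thm:NRS}. (The non-negative profiles used to prove that part can be approximated from below by smooth compactly supported ones.) In particular $\gamma>-n$, and Fatou's lemma extends the estimate to Schwartz functions.

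Note that $(n-1+2\b)p-2=2\nu p-2>0$, so we may assume that $\gamma>0$. Testing on one packet gives
$$
4^{-j\nu p}2^{-j(n-1)}\lesssim2^{-j(n+1+\gamma)},
$$
that is, $\gamma\le2\nu p-2$.

Now let $n\in\{2,3\}$ and $\gamma=2\nu p-2$. Then $p>2$, by \eqref{c1} and \eqref{c2}. There is a function $s\ge0$, defined almost everywhere on $[0,1]^{n-1}$, with these properties:
\begin{itemize}
\item[(i)] $s$ oscillates by at most $4^{-j}$ on each dyadic cube of side $2^{-j}$, and $s\le4^{-j}$ on $[0,2^{-j}]^{n-1}$;
\item[(ii)] $|\theta-\theta'|^2\lesssim|s(\theta)-s(\theta')|$.
\end{itemize}
For $n=3$ take the inverse of Hilbert's space-filling curve. For $n=2$ restrict that inverse to the diagonal. We identify $[0,1]^{n-1}$ with a piece of $S^{n-1}$ by a bi-Lipschitz chart.

Let $J$ be large. For each dyadic cube $I\subset[0,2^{-J}]^{n-1}$ of side $2^{-j}$, $J\le j\le2J$, pick $\w_I\in I$ in the domain of $s$ and put $\phi_I=\phi_{j,\w_I,s(\w_I)}$. With independent random signs, define
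$$
f=\sum_{j=J}^{2J}4^{j\nu}\sum_I\pm\phi_I .
$$
Suppose that at some $y$ the parenthesis in \eqref{pk1} is at most $k$ for two cubes $I,I'$ of side $2^{-j}$. By (ii),
$$
|\w_I-\w_{I'}|^2\lesssim k4^{-j}+k2^{-j}|\w_I-\w_{I'}|,
$$
so $|\w_I-\w_{I'}|\lesssim k2^{-j}$. Hence $F_j=\sum_I|\phi_I|$, summed over the cubes of side $2^{-j}$, is $O(1)$. Since $4^{j\nu}$ grows geometrically, $|f|^p\lesssim\sum_j4^{j\nu p}F_j$. By \eqref{pk1},
$$
\int|f|^p|y|^\gamma dy\lesssim\sum_{j=J}^{2J}4^{j\nu p}2^{(j-J)(n-1)}2^{-j(n+1+\gamma)}\simeq J\,2^{-J(n-1)}.
$$

On the other hand, let $1\le|x|\le2$ with $x/|x|\in[0,2^{-J}]^{n-1}$, and take $t=|x|+s(x/|x|)$. By (i), \eqref{pk2} applies to one packet of every generation $j$. Khintchine's inequality gives
$$
\mathbb E\int(M_*^\b f)^p|x|^\gamma dx\gtrsim J^{p/2}\,2^{-J(n-1)}.
$$
Since $p>2$, letting $J\to\infty$ contradicts boundedness. \qed

\begin{thebibliography}{99}

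\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{CNR} \'O. Ciaurri, A. Nowak, L. Roncal, \emph{Maximal estimates for a generalized spherical mean Radon transform acting on radial functions}, arXiv:1811.01246.

\bibitem{Cl} L. Cladek, \emph{Radial Fourier multipliers in $\RR^3$ and $\RR^4$}, Anal. PDE 11 (2018).

\bibitem{Co} A. C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier 32 (1982).

\bibitem{DV} J. Duoandikoetxea, L. Vega, \emph{Spherical means and weighted inequalities}, J. London Math. Soc. 53 (1996).

\bibitem{FLLRS} M. Fraccaroli, J. Lee, N. Lei, J. Roos, A. Seeger, \emph{Endpoint power weight inequalities for spherical maximal functions}, arXiv:2610.18316.

\bibitem{GHLW} S. Gan, D. He, X. Li, S. Wu, \emph{On local smoothing estimates for wave equations}, arXiv:2502.05973.

\bibitem{GWZ} L. Guth, H. Wang, R. Zhang, \emph{A sharp square function estimate for the cone in $\RR^3$}, Ann. of Math. 192 (2020).

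\bibitem{HNS} Y. Heo, F. Nazarov, A. Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. 206 (2011).

\bibitem{KOV} A. K\"aenm\"aki, T. Orponen, L. Venieri, \emph{A Marstrand-type restricted projection theorem in $\RR^3$}, arXiv:1708.04859.

\bibitem{Lee} J. Lee, \emph{The critical weighted inequalities of the spherical maximal function}, arXiv:2309.00068.

\bibitem{LSSY} N. Liu, M. Shen, L. Song, L. Yan, \emph{$L^p$ bounds for Stein's spherical maximal operators}, arXiv:2303.08655.

\bibitem{MO} D. Maldague, A. Ortiz, \emph{Tangency counting for well-spaced circles}, arXiv:2504.14118.

\bibitem{MYZ} C. Miao, J. Yang, J. Zheng, \emph{On local smoothing problems and Stein's maximal spherical means}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{NTV} F. Nazarov, S. Treil, A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

\bibitem{NRS} A. Nowak, L. Roncal, T.Z. Szarek, \emph{Endpoint estimates and optimality for the generalized spherical maximal operator on radial functions}, arXiv:2201.00327.

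\bibitem{OA} OpenAI, \emph{Critical local smoothing for the three-dimensional wave equation}, September 24, 2026, github.com/openai/math; and a manuscript of October 25, 2026 for all dimensions, as reported in \cite{Ro}.

\bibitem{PRS} M. Pramanik, K.M. Rogers, A. Seeger, \emph{A Calder\'on--Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators}, Studia Math. 202 (2011).

\bibitem{Ro} L. Roncal, \emph{Stein's generalized spherical maximal operator}, arXiv:2611.05154.

\bibitem{St1} E.M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976).

\bibitem{St2} E.M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Te} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085; see also arXiv:2610.12681.

\bibitem{Wo} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).

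\end{thebibliography}

\end{document}
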